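\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fd}{\operatorname{fd}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\bary}{\operatorname{bar}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{The least dimension of $\CAT$ spaces on which matrix groups and higher rank lattices act without fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The group $\SL_n(\Z)$ has no fixed point in its symmetric space, whose dimension is $n(n+1)/2-1$. We prove that for $n\geq 3$ it fixes a point in every complete $\CAT$ space of smaller dimension on which it acts by isometries. This was previously known only in dimensions below $n-1$. Parabolic isometries are allowed, and the space need not be locally compact. The analogous sharp result is proved for all lattices in simple Lie groups of higher rank. As an application, we compute the least dimension of a fixed-point-free action of the elementary group $E_n(R)$, $n\geq 3$, for every finitely generated commutative ring $R$.
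\end{abstract}

\section{Introduction}

Special linear groups act without fixed points on two classical kinds of $\CAT$ spaces. The affine building of $\SL_n(\Q_p)$ has dimension $n-1$, and the symmetric space $\SL_n(\R)/\mathrm{SO}(n)$ has dimension $n(n+1)/2-1$. Let $E_n(R)$ be the elementary group over a ring $R$. For finitely generated $R$, Ye \cite[Theorem 1.1]{ye} shows that the extended elementary group $E_n'(R)$, which contains $E_n(R)$ with index at most two, has a fixed point in every complete $\CAT$ space of dimension less than that of the building. The subgroup $\SL_n(\Z)$ fixes a vertex of the building, so for $R=\Z$ the whole range between the two dimensions was left open. Our first result closes this gap.

\begin{theorem}\label{main}
Let $n\geq 3$ and let $R$ be an associative ring with identity. Suppose that $E_n(R)$ acts by isometries on a complete $\CAT$ space $X$ with
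\[
\dim X<\frac{n(n+1)}{2}-1 .
\]
Then the image of $\SL_n(\Z)$ has a fixed point, and so does each elementary matrix. The whole group $E_n(R)$ has a fixed point in each of the following cases:
\begin{enumerate}
\item[(1)] $R$ is a finitely generated ring and $\dim X<n-1$;
\item[(2)] $R$ is commutative and its additive group is finitely generated.
\end{enumerate}
\end{theorem}

Case (1) replaces $E_n'(R)$ by $E_n(R)$ in Ye's theorem. Case (2) replaces the linear bound by a quadratic one, which is sharp for $R=\Z$.

The subject begins with Serre's fixed point theorem for actions of $\SL_3(\Z)$ on trees \cite{serre}. Using Helly's theorem, Farb \cite{farb} obtained fixed points in dimensions below the rank for \emph{semisimple} actions of Chevalley groups; see \cite{ye0} for noncommutative rings. Bridson \cite{bridson} allows parabolic isometries and studies the least dimension of a fixed-point-free action. For $\SL_n(\Z)$ he bounds it below by $n-1$ for odd $n$ and by $n-2$ for even $n$. After progress by Fr\k{a}czyk and Lowe \cite{fl}, Farb's conjecture was recently proved by S.~Bader, Sh.~Bader, U.~Bader and Sauer \cite{bbbs}. They show that an irreducible lattice in a semisimple Lie group with property (T) has a finite orbit in every contractible simplicial complex of dimension less than the rank. Their complexes need not be $\CAT$, but for $\SL_n(\Z)$ the bound is again $n-1$. There are also superrigidity theorems with $\CAT$ targets. Those of Monod \cite{monod} and Gelander--Karlsson--Margulis \cite{gkm} concern lattices in products. That of Caprace and Monod \cite{cm} covers $\SL_n(\Z)$, but for proper spaces and under additional assumptions such as cocompactness of the isometry group.

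The following notation is convenient for stating the other results.

\begin{definition}
For a group $\Gamma$, let $\fd(\Gamma)$ be the least dimension of a complete $\CAT$ space on which $\Gamma$ acts by isometries without a fixed point. Put $\fd(\Gamma)=\infty$ if there is no such space of finite dimension.
\end{definition}

Thus $\Gamma$ has the property $\mathcal{FA}_d$ of \cite{ye} whenever $d<\fd(\Gamma)$, and $\fd(\Gamma)$ corresponds to $\mathrm{FixDim}(\Gamma)+1$ in \cite{bridson}.

\begin{theorem}\label{rings}
Let $n\geq 3$ and let $R$ be an infinite, finitely generated commutative ring.
\begin{enumerate}
\item[(1)] If the additive group of $R$ is not finitely generated, then $\fd(E_n(R))=n-1$.
\item[(2)] If the additive group of $R$ is finitely generated, then
\[
\fd(E_n(R))=
\begin{cases}
n(n+1)/2-1 & \text{if there is a ring homomorphism } R\to\R,\\
n^2-1 & \text{otherwise.}
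\end{cases}
\]
\end{enumerate}
\end{theorem}

Ring homomorphisms are unital. For example, $\fd$ takes the values $2$, $5$ and $8$ on $\SL_3(\Z[1/p])$, $\SL_3(\Z)$ and $\SL_3(\Z[\sqrt{-1}])$. Both theorems are deduced from a result on lattices, cocompact or not.

\begin{theorem}\label{lattice}
Let $G=\prod_i G_i$ be a finite product of connected simple Lie groups, each with finite center and real rank at least two. Let $S_i$ be the symmetric space of $G_i$. Then every irreducible lattice $\Gamma<G$ satisfies
\[
\fd(\Gamma)=\min_i\dim S_i .
\]
In particular, $\fd(\Gamma)=n(n+1)/2-1$ for every lattice $\Gamma<\SL_n(\R)$, $n\geq 3$.
\end{theorem}

The main case is that of a simple group $G$. We choose a suitable fixed-point-free $\Gamma$-space $X$ of the least dimension and construct an equivariant Lipschitz map from $X$ back to the symmetric space. A degree argument then bounds $\dim X$ from below. The map is an integral of exponentials of Busemann functions, in the spirit of Besson--Courtois--Gallot \cite{bcg}. The key point is the convergence of this integral (Proposition \ref{tail}), which comes from the spectral gap of a Levi subgroup. The Busemann functions are supplied by the ergodic theorem of Karlsson and Margulis \cite{km}. Other borrowed ideas are credited where they are used.

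\section{Notations and basic facts}

All actions on metric spaces are by isometries. The letter $C$ denotes a constant which may change from line to line.

\subsection{$\CAT$ spaces}

Our reference is \cite{bh}. Let $X$ be a complete $\CAT$ space. A group with a bounded orbit in $X$ has a fixed point. The nearest point projection onto a non-empty closed convex subset is $1$-Lipschitz and commutes with the isometries preserving that subset.

By $\dim X$ we mean the supremum of the covering dimensions of the compact subsets of $X$. This is Kleiner's geometric dimension \cite[Theorem A]{kleiner}. It is at most the covering dimension of $X$, and the two agree for buildings and symmetric spaces. Hence our theorems hold for either notion.

\begin{lemma}\label{dim}
Let $\nu<\infty$.
\begin{enumerate}
\item[(1)] (\cite[Proposition 6]{ik}) An ultralimit of complete $\CAT$ spaces of dimension at most $\nu$ is a complete $\CAT$ space of dimension at most $\nu$.
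\item[(2)] (\cite{hurewicz}, applied to compact subsets) If $\dim X=\nu$, then $\dim(X\times[0,1])=\nu+1$.
\item[(3)] (Helly's theorem, \cite[Theorem 1.1]{ivanov}) If $\dim X\leq\nu$, then finitely many convex subsets of $X$ have a common point as soon as any $\nu+1$ or fewer of them do.
\end{enumerate}
\end{lemma}

A probability measure $m$ on $X$ with separable support and finite first moment has a barycenter $\bary(m)$. This construction commutes with isometries, satisfies Jensen's inequality for continuous convex functions, and is $1$-Lipschitz for the $L^1$-Wasserstein distance \cite[Theorems 6.2 and 6.3]{sturm}. In particular, for probability vectors $(w_j),(w_j')$ and any $x\in X$,
\begin{equation}\label{bar}
d\Big(\bary\big(\textstyle\sum w_j\delta_{z_j}\big),\bary\big(\sum w_j'\delta_{z_j}\big)\Big)\leq\sum|w_j-w_j'|\,d(x,z_j).
\end{equation}

An action is \emph{minimal} if there is no proper non-empty closed convex invariant subset. In that case every invariant continuous convex function is constant, as one sees from its sublevel sets. The next lemma is standard (cf.\ \cite{monod}).

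\begin{lemma}\label{minimal}
Let a group $H$ act on $X$. Suppose that for some $x\in X$ the set $D=\{z: d(z,hz)\leq d(x,hx)\text{ for all }h\in H\}$ is bounded. Then $H$ acts minimally on some non-empty closed convex subset of $X$.
\end{lemma}

\begin{proof}
The set $D$ is closed and convex. It meets every non-empty closed convex invariant subset, since it contains the projection of $x$ to that subset. A chain of non-empty bounded closed convex sets has non-empty intersection \cite[Theorem 14]{monod}. Apply Zorn's lemma.
\end{proof}

The Busemann function of a unit speed ray $\rho$ is $b(x)=\lim_{t\to\infty}(d(x,\rho(t))-t)$. It is $1$-Lipschitz. The Busemann functions of asymptotic rays differ by a constant.

\begin{lemma}\label{opposite}
Let $\rho^{\pm}$ be rays from $x_0$ with $d(\rho^+(t),\rho^-(t))/2t\to1$, and let $b^\pm$ be their Busemann functions. Then $b^++b^-+\varepsilon\, d(x_0,\cdot)$ is bounded below on $X$ for every $\varepsilon>0$.
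\end{lemma}

\begin{proof}
Let $\ell=d(x_0,x)>0$. By the $\CAT$ inequality, $t\mapsto d(x,\rho^\pm(t))^2-t^2$ is convex. Its slope at infinity is $2b^\pm(x)$, so
\[
d(x,\rho^\pm(t))^2\leq \ell^2+t^2+2t\,b^\pm(x).
\]
The sum of the two left hand sides is at least $\frac12 d(\rho^+(t),\rho^-(t))^2$. Hence
\[
b^+(x)+b^-(x)\geq-\frac{\ell^2}{t}-t\Big(1-\frac{d(\rho^+(t),\rho^-(t))^2}{4t^2}\Big).
\]
For $t=2\ell/\varepsilon$ the right hand side is $-\varepsilon\ell/2-o(\ell)$ as $\ell\to\infty$. On bounded sets $b^++b^-$ is bounded.
\end{proof}

\begin{lemma}[{Karlsson--Margulis \cite[Theorem 2.1]{km}}]\label{KM}
Let a countable group $\Gamma$ act on $X$, and let $x_0\in X$. Let $T$ be an ergodic measure preserving transformation of a probability space $\Omega$, and $w:\Omega\to\Gamma$ a measurable map with $\int d(x_0,wx_0)<\infty$. Put $w_j(z)=w(z)w(Tz)\cdots w(T^{j-1}z)$ and $\lambda=\lim\frac1j\int d(x_0,w_jx_0)$. If $\lambda>0$, then for almost every $z$ there is a unique ray $\rho$ from $x_0$ with $d(w_j(z)x_0,\rho(\lambda j))=o(j)$.
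\end{lemma}

\subsection{Lattices}

From here until the end of Section \ref{sec:lattice}, $G$ and $\Gamma$ are as in Theorem \ref{lattice}. Irreducibility means that $\Gamma G_i$ is dense in $G$ for each $i$. Fix an Iwasawa decomposition $G=ANK$, and write $\mathfrak a=\bigoplus\mathfrak a_i$ for the Lie algebra of $A$. Let $S=G/K=\prod S_i$, with base point $s_0=K$. Put
\[
|g|=d(s_0,gs_0),\qquad r(s)=d(s,\Gamma s_0),\qquad r(g)=r(gs_0).
\]
Let $\Omega=\Gamma\backslash G$, with its invariant probability measure $\mu$. We identify functions on $\Omega$, such as $r$, with left $\Gamma$-invariant functions on $G$, and likewise for subsets. The group $G$ acts on $L^2(\Omega)$ by $(\pi(h)v)(g)=v(gh)$. The subspace of functions of mean zero is denoted by $L^2_0$. We use the following known facts.

\begin{enumerate}
\item[(L1)] $\Gamma$ has property (T) (see \cite{zimmer}). So it has a finite generating set $\Sigma$, and each of its isometric actions on a Euclidean space has a fixed point.
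\item[(L2)] The word length of $\gamma\in\Gamma$ is at most $C(1+|\gamma|)$ (Lubotzky--Mozes--Raghunathan \cite{lmr}).
\item[(L3)] For $0\neq H\in\mathfrak a_i$, the element $\exp H$ acts ergodically on $\Omega$ (Moore; see \cite{zimmer}).
\item[(L4)] If a unitary representation of $G_i$ has no non-zero invariant vector, then some tensor power of it is contained in a multiple of the regular representation (Cowling \cite{cowling}).
\end{enumerate}

Part (2) of the next lemma is the usual passage from a spectral gap to concentration of measure (cf.\ \cite{gm}).

\begin{lemma}\label{gap}
Let $\Lambda<G_i$ be a discrete free subgroup with basis $l_1,l_2$.
\begin{enumerate}
\item[(1)] $\|v\|\leq C\max_j\|\pi(l_j)v-v\|$ for all $v\in L^2_0$.
\item[(2)] There is $C_0$ such that, whenever $\mu(E)>0$ and $\mu(E')\geq1/2$, there are $g\in E$ and $l\in\Lambda$ with $gl\in E'$ and $|l|\leq C_0(1-\log\mu(E))$.
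\item[(3)] The function $r$ has finite moments of all orders on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, then $\Lambda$ has almost invariant vectors in $L^2_0$, and hence in all its tensor powers. By (L3) and (L4), it has almost invariant vectors in a multiple of $\ell^2(\Lambda)$. This is impossible, since $\Lambda$ is not amenable.

By (1), the positive operator $T=\frac12+\frac18\sum_j(\pi(l_j)+\pi(l_j^{-1}))$ has norm $\theta<1$ on $L_0^2$. Thus
\[
\langle T^j1_{E'},1_E\rangle\geq\tfrac12\mu(E)-\theta^j\mu(E)^{1/2}.
\]
This is positive for some $j\leq C(1-\log\mu(E))$, which gives (2).

For (3), choose $t_0$ so that $E'=\{r\leq t_0\}$ has measure at least $1/2$, and apply (2) to $E=\{r\geq t\}$. Since $|r(gl)-r(g)|\leq|l|$, the measure of $E$ decays exponentially in $t$.
\end{proof}

\subsection{Matrix groups}

Let $n\geq3$. For $i\neq j$ and $x\in R$, the elementary matrix $e_{ij}(x)$ differs from the identity only by the entry $x$ in position $(i,j)$. These matrices generate $E_n(R)$, and $E_n(\Z)=\SL_n(\Z)$. For distinct $i,j,k$ we have
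\begin{equation}\label{comm}
e_{ij}(x)e_{ij}(y)=e_{ij}(x+y),\qquad [e_{ik}(x),e_{kj}(y)]=e_{ij}(xy).
\end{equation}
Given an action on $X$, call a subset $B$ of the group \emph{bounded} if $Bx_0$ is bounded for some, hence any, $x_0\in X$. A finite product of bounded sets is bounded. A subgroup is bounded if and only if it has a fixed point.

\begin{lemma}\label{root}
Let $E_n(R)$ act on $X$, and suppose that $e_{12}(1)$ has a fixed point. Then $e_{ij}(V)$ is bounded for every finitely generated additive subgroup $V<R$.
\end{lemma}

\begin{proof}
The matrices $e_{ik}(1)$ are all conjugate, so each generates a bounded subgroup. By (\ref{comm}), $e_{ij}(x)^m=[e_{ik}(1)^m,e_{kj}(x)]$. Hence $\langle e_{ij}(x)\rangle$ is bounded for each $x$. The group $e_{ij}(V)$ is a finite product of such cyclic groups.
\end{proof}

\section{Actions of the least dimension}

The group $\Gamma$ has no fixed point in $S_i$, since its projection to $G_i$ is a lattice or is dense. Therefore
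\[
\nu:=\fd(\Gamma)\leq\min_i\dim S_i<\infty .
\]
In this section we choose a good action in dimension $\nu$. For any action put $\delta(x)=\max_{\sigma\in\Sigma}d(x,\sigma x)$. For a function $\varphi$ and points $x,x'$ with midpoint $m$, put
\[
\df(\varphi;x,x')=\varphi(x)+\varphi(x')-2\varphi(m).
\]
This is non-negative when $\varphi$ is convex.

\begin{proposition}\label{reduction}
The group $\Gamma$ acts without a fixed point on a separable complete $\CAT$ space $X$ of dimension $\nu$ such that:
\begin{enumerate}
\item[(1)] the sublevel sets of $\delta$ are bounded;
\item[(2)] the action is minimal;
\item[(3)] there are $\varepsilon_0>0$ and finitely many pairs $(x_j,x_j')$ in $X$ with
\[
\textstyle\sum_j\df(d(z,\cdot);x_j,x_j')\geq\varepsilon_0\quad\text{for all }z\in X.
\]
\end{enumerate}
\end{proposition}

The first step below is Gromov's rescaling argument. The second follows \cite{ik} and \cite[Section 2.1]{hijkw}.

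\begin{proof}
\emph{Step 1.} Start with a fixed-point-free action in dimension $\nu$. For each $j$ there is a point $z_j$ such that $\delta\geq\delta(z_j)/2$ on the ball of radius $j\delta(z_j)$ about $z_j$. Otherwise, repeatedly halving $\delta$ would give a Cauchy sequence converging to a fixed point. Divide the metric by $\delta(z_j)$ and take the ultralimit with base points $z_j$. We obtain a $\Gamma$-space $X_1$ with $\dim X_1\leq\nu$ and $\delta\geq1/2$.

\emph{Step 2.} Suppose that a sublevel set of $\delta$ in $X_1$ is unbounded. Being convex, it contains segments whose lengths tend to infinity. Take the ultralimit of $X_1$ based at their midpoints. It is a $\Gamma$-space of dimension at most $\nu$ with $\delta\geq1/2$. It contains a line $\ell$ such that $d(\ell(t),\gamma\ell(t))$ is bounded in $t$ for each $\gamma$. The union of the lines parallel to $\ell$ is closed, convex and invariant, and it splits as $Z\times\R$ \cite[II.2.14]{bh}. The group preserves the splitting and acts on $\R$ by translations, hence trivially by (L1). So it has no fixed point in $Z$. But $\dim Z<\nu$ by Lemma \ref{dim}(2), a contradiction.

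Thus (1) holds in $X_1$. Let $X\subseteq X_1$ be a minimal subset given by Lemma \ref{minimal}. It is the closed convex hull of an orbit, so it is separable. It satisfies (1) and (2), and $\dim X=\nu$ by the definition of $\nu$.

\emph{Step 3.} We show that every Lipschitz function on $X$ which is affine along geodesics is constant. Let $\mathcal A$ be the space of such functions modulo constants. Suppose that $h_1,\dots,h_{\nu+1}$ are independent in $\mathcal A$. Then $h=(h_1,\dots,h_{\nu+1})$ maps some points $z_0,\dots,z_{\nu+1}$ to affinely independent points. Jensen's inequality for $\pm h_j$ gives $h(\bary(\sum w_j\delta_{z_j}))=\sum w_jh(z_j)$. Hence the barycenter map embeds a $(\nu+1)$-simplex in $X$, which is impossible. So $\mathcal A$ has finite dimension.

Fix $x_0\in X$ and define $e:X\to\mathcal A^*$ by $e(x)(h)=h(x)-h(x_0)$. This map is affine along geodesics and equivariant for an affine action of $\Gamma$ on $\mathcal A^*$. The linear part of this action preserves the dual of the Lipschitz norm, hence also some Euclidean norm. By (L1) there is a fixed point $v$. The function $\|e(x)-v\|^2$ is convex and invariant, so it is constant. By strict convexity $e$ is constant, that is, $\mathcal A=0$.

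\emph{Step 4.} Suppose that (3) fails. Then there are $z_j\in X$ with $\df(d(z_j,\cdot);x,x')\to0$ for all $(x,x')$ in a countable dense subset of $X\times X$. Let $\omega$ be a non-principal ultrafilter. The function $\lim_\omega(d(z_j,\cdot)-d(z_j,x_0))$ is Lipschitz and affine, so Step 3 gives
\begin{equation}\label{flat}
\lim\nolimits_\omega\big(d(z_j,x)-d(z_j,x')\big)=0\quad\text{for all }x,x'\in X.
\end{equation}
For $x\neq x'$ with midpoint $m$ we have
\[
d(z_j,m)^2\leq\tfrac12d(z_j,x)^2+\tfrac12d(z_j,x')^2-\tfrac14d(x,x')^2 .
\]
Together with (\ref{flat}), this forces $\lim_\omega d(z_j,x_0)=\infty$.

For $t\in[0,1]$ let $c_j(x,t)$ be the point of $[x,z_j]$ at distance $t$ from $x$. Let $c(x,t)$ be the corresponding point of the ultrapower $X^\omega$. Comparison with Euclidean triangles shows that $c$ is $1$-Lipschitz in each variable. For $x'\in X$, the triangle inequality and (\ref{flat}) give
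\[
d(x',c(x,t))\geq\lim\nolimits_\omega\big(d(x',z_j)-d(x,z_j)+t\big)=t=d(x,c(x,t)).
\]
So $x$ is the projection of $c(x,t)$ to $X$, and $t$ is its distance from $X$. Thus $c:X\times[0,1]\to X^\omega$ is continuous and injective, and it embeds every compact subset. This contradicts parts (1) and (2) of Lemma \ref{dim}.
\end{proof}

We fix this space $X$ and a point $x_0\in X$ until the end of Section \ref{sec:lattice}.

\section{The induced action and its drift}

\begin{lemma}\label{mapf}
There are a $\Gamma$-equivariant map $f:S\to X$ and a constant $C_1$ such that:
\begin{enumerate}
\item[(1)] $d(f(s),x_0)\leq C_1(1+d(s,s_0))$;
\item[(2)] $d(f(s),f(s'))\leq C_1(1+r(s)+d(s,s'))$;
\item[(3)] $d(f(s),f(s'))\leq C_1(1+r(s))\,d(s,s')$ when $d(s,s')\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\beta>1$ with $\sum_\gamma e^{-(\beta-1)|\gamma|}<\infty$. Let $(w_\gamma(s))_{\gamma\in\Gamma}$ be the probability vector proportional to $(e^{-\beta d(s,\gamma s_0)})$. Then $w_\gamma(s)\leq e^{2\beta d(s,s_0)-\beta|\gamma|}$. By concavity of the logarithm,
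\[
\sum w_\gamma(s)|\gamma|\leq\log\sum w_\gamma(s)e^{|\gamma|}\leq2\beta d(s,s_0)+C.
\]
By (L2) we get $\sum w_\gamma(s)d(x_0,\gamma x_0)\leq C(1+d(s,s_0))$. Hence the equivariant map $f(s)=\bary(\sum w_\gamma(s)\delta_{\gamma x_0})$ satisfies (1).

In (2) and (3) we may translate by $\Gamma$ and assume that $r(s)=d(s,s_0)$. Then (2) follows from (1). Each $\log w_\gamma$ is $2\beta$-Lipschitz, so $|w_\gamma(s)-w_\gamma(s')|\leq Cw_\gamma(s)d(s,s')$ when $d(s,s')\leq1$. Now (3) follows from (\ref{bar}).
\end{proof}

Write $f(g)=f(gs_0)$ for $g\in G$. We use the induced space, as in \cite{monod}. For measurable $\Gamma$-equivariant maps $y,y':G\to X$, taken modulo null sets, put
\[
d_1(y,y')=\int_\Omega d(y(g),y'(g))\,d\mu,\qquad d_2(y,y')^2=\int_\Omega d(y(g),y'(g))^2\,d\mu .
\]
Then $d_1\leq d_2$. The set $Y=\{y:d_2(y,f)<\infty\}$ with the metric $d_2$ is a separable complete $\CAT$ space, in which midpoints are taken pointwise. Let $(hy)(g)=y(gh)$. Lemmas \ref{mapf}(2) and \ref{gap}(3) give $d_2(f,hf)\leq C(1+|h|)$. So $G$ acts on $Y$, preserving $d_1$ and $d_2$. The action is continuous, because a measurable homomorphism from $G$ to the Polish group $\mathrm{Isom}(Y)$ is continuous.

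\begin{lemma}\label{Ymin}
The group $G$ acts minimally on a non-empty closed convex subset $Y_0\subseteq Y$. Moreover, there are $\varepsilon_1>0$ and finitely many pairs $(y_j,y_j')$ in $Y_0$ with
\[
\textstyle\sum_j\df(d_1(y,\cdot);y_j,y_j')\geq\varepsilon_1\quad\text{for all }y\in Y.
\]
\end{lemma}

\begin{proof}
Suppose that $d_2(y,hy)\leq d_2(f,hf)$ for all $h$. By Lemma \ref{minimal}, the first claim follows if we bound $d_2(y,f)$ independently of $y$. Put $v(g)=d(y(g),f(g))$. Then $\|\pi(h)v-v\|\leq2d_2(f,hf)$, so Lemma \ref{gap}(1) gives $\|v-\int v\|\leq C$. It remains to bound $v$ on a set of definite measure.

Let $O\subset G$ be a non-empty relatively compact open set which injects into $\Omega$. For $\sigma\in\Sigma\cup\{1\}$, the substitution $\sigma g'=gh$ gives
\[
\int_O\int_O d(y(g),\sigma y(g'))^2\,dg\,dg'\leq\int_{O^{-1}\sigma O}d_2(y,hy)^2\,dh\leq C.
\]
Since $d(y(g),\sigma y(g))\leq d(y(g),\sigma y(g'))+d(y(g'),y(g))$, we get $\int_O\delta(y(g))^2dg\leq C$. So on at least half of $O$ the point $y(g)$ lies in a fixed sublevel set of $\delta$. By Proposition \ref{reduction}(1), we have $v\leq C$ there. This proves that $Y_0$ exists.

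Choose $y_0\in Y_0$. Its essential range is a non-empty $\Gamma$-invariant subset of $X$. By minimality of $X$, the points obtained from it by repeatedly taking midpoints are dense. So the points $x_j,x_j'$ of Proposition \ref{reduction}(3) can be approximated by iterated midpoint expressions in finitely many points $z_\alpha$ of the essential range. For $\eta>0$, each set $E_\alpha=\{g:d(y_0(g),z_\alpha)<\eta\}$ has positive Haar measure. By Fubini's theorem there are $h_\alpha\in G$ such that $E=\bigcap E_\alpha h_\alpha^{-1}$ has positive measure. Substitute $h_\alpha y_0$ for $z_\alpha$ in the midpoint expressions, and call the results $y_j,y_j'\in Y_0$. If the approximation is good and $\eta$ is small, then
\[
\textstyle\sum_j\df(d(z,\cdot);y_j(g),y_j'(g))\geq\varepsilon_0/2\quad\text{for all }g\in\Gamma E,\ z\in X.
\]
For all other $g$ the sum is non-negative. Put $z=y(g)$ and integrate over $\Omega$.
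\end{proof}

For $H\in\mathfrak a$ define the drift
\[
\lambda(H)=\lim_{t\to\infty}\frac1t\,d_1(y,\exp(tH)y).
\]
The limit exists by subadditivity and does not depend on $y\in Y$. The next proposition is a counterpart, for the action of $A$, of Izeki's theorem on random walks \cite{izeki}. Our proof applies amenability to a set of convex functions, an idea that goes back to Adams and Ballmann \cite{ab}.

\begin{proposition}\label{drift}
There is an index $i$ such that $\lambda(H)>0$ for all non-zero $H\in\mathfrak a_i$.
\end{proposition}

\begin{proof}
Consider the functions $d_1(y,\cdot)-d_1(y,y_0)$ on $Y_0$, for $y\in Y_0$. Let $\mathcal K$ be their closed convex hull for pointwise convergence. It is compact. Its members are convex and $1$-Lipschitz for $d_1$. By Lemma \ref{Ymin}, none of them is constant. The group $G$ acts continuously and affinely on $\mathcal K$ by $(g\varphi)(y)=\varphi(g^{-1}y)-\varphi(g^{-1}y_0)$. The solvable group $AN$ fixes some $\varphi\in\mathcal K$. This means that
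\[
\varphi(hy)=\varphi(y)+\chi(h)\qquad(h\in AN,\ y\in Y_0)
\]
for a continuous homomorphism $\chi:AN\to\R$.

Suppose that $\chi=0$. Then $\sup_{g\in G}\varphi(gy)=\max_{k\in K}\varphi(ky)$ is an invariant Lipschitz convex function of $y\in Y_0$, so it equals a constant $c$. The barycenter $\bar y$ of the orbit $Ky$ is fixed by $K$. Hence
\[
c=\varphi(\bar y)\leq\int_K\varphi(ky)\,dk\leq c .
\]
By continuity $\varphi(y)=c$ for every $y$, a contradiction.

So $\chi\neq0$. As $\chi$ vanishes on $N=[AN,AN]$, there is $H\in\mathfrak a$ with $\lambda(H)\geq|\chi(\exp H)|>0$. Since $A$ is abelian, $\lambda$ is a seminorm on $\mathfrak a$, and it is invariant under the Weyl group. Its kernel is therefore a proper invariant subspace. The Weyl group acts irreducibly on each $\mathfrak a_i$, so this kernel meets some $\mathfrak a_i$ trivially.
\end{proof}

\section{Busemann functions and a map to the symmetric space}

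Fix $i$ as in Proposition \ref{drift}. Choose a non-zero $H\in\mathfrak a_i$ on which all simple roots but one vanish. Put $a=\exp H$ and $\lambda=\lambda(H)>0$. Let $L$ be the centralizer of $H$ in $G$. Let $\mathfrak u^+$ and $\mathfrak u^-$ be the sums of the positive and of the negative eigenspaces of $\operatorname{ad}H$. Then $Q^\pm=L\exp\mathfrak u^\pm$ are opposite maximal parabolic subgroups of $G$.

Since $G_i$ has rank at least two, some root of $G_i$ vanishes on $H$. So $L\cap G_i$ contains a closed connected subgroup locally isomorphic to $\SL_2(\R)$. We fix a discrete free subgroup $\Lambda$ of rank two in it. Note that $\Lambda$ commutes with $a$, and that every homomorphism $Q^\pm\to\R$ vanishes on $\Lambda$.

\begin{lemma}\label{rays}
There are conull sets $G^\pm=\Gamma G^\pm Q^\pm\subseteq G$ and rays $\rho_g^\pm$ from $x_0$, depending measurably on $g\in G^\pm$, such that:
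\begin{enumerate}
\item[(1)] $d(f(ga^{\pm j}),\rho^\pm_g(\lambda j))=o(j)$ as $j\to\infty$;
\item[(2)] $\rho^\pm_{\gamma gq}$ is asymptotic to $\gamma\rho^\pm_g$ for $\gamma\in\Gamma$ and $q\in Q^\pm$;
\item[(3)] $d(\rho_g^+(t),\rho_g^-(t))/2t\to1$ for almost every $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Omega$ with a Borel fundamental domain on which $|g|=r(g)$. For $g$ in this domain write $ga=w(g)T(g)$, with $w(g)\in\Gamma$ and $T(g)$ in the domain. The map $T$ is ergodic by (L3). Since $|w(g)|\leq r(g)+|a|+r(Tg)$, the function $d(x_0,wx_0)$ is integrable by (L2). In the notation of Lemma \ref{KM} we have $ga^j=w_j(g)T^j(g)$, so
\[
d(f(ga^j),w_j(g)x_0)\leq C_1(1+r(ga^j)).
\]
The integral of the right hand side does not depend on $j$, so the constant $\lambda$ of Lemma \ref{KM} is $\lambda(H)$. Also $r(ga^j)=o(j)$ almost everywhere, since $r$ is integrable.

Let $G^+$ be the set of all $g\in G$ such that $r(ga^j)=o(j)$ and there is a ray $\rho_g^+$ as in (1). This set is $\Gamma$-invariant, and it is conull by Lemma \ref{KM}. The ray is the limit of the segments $[x_0,f(ga^j)]$, so it is unique and measurable in $g$. For $q\in Q^+$ the elements $a^{-j}qa^j$, $j\geq0$, stay in a compact set. By Lemma \ref{mapf}(2), $d(f(ga^j),f(gqa^j))=o(j)$ for $g\in G^+$. Hence $G^+Q^+=G^+$ and (2) holds. The other sign is treated in the same way with $a^{-1}$.

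By (1), the function $d(f(ga^{-j}),f(ga^j))/2\lambda j$ converges almost everywhere to the limit in (3), which exists by convexity. On $\Omega$ it has the same distribution as $d(f(g),f(ga^{2j}))/2\lambda j$, which converges to $1$. This proves (3).
\end{proof}

Let $b_g^\pm$ be the Busemann function of $\rho_g^\pm$. We now choose the additive constants equivariantly.

\begin{lemma}\label{normal}
After shrinking the conull sets $G^\pm=\Gamma G^\pm Q^\pm$, there are non-zero continuous homomorphisms $\chi^\pm:Q^\pm\to\R$ and measurable functions $B^\pm:G^\pm\times X\to\R$ such that $B^\pm(g,\cdot)-b_g^\pm$ is constant on $X$ and
\[
B^\pm(\gamma gq,\gamma x)=B^\pm(g,x)+\chi^\pm(q)\qquad(\gamma\in\Gamma,\ q\in Q^\pm).
\]
\end{lemma}

\begin{proof}
We treat the sign $+$ and drop it from the notation. For $q\in Q$ put
\[
c(q)(g)=b_g(f(g))-b_g(f(gq)).
\]
By Lemma \ref{rays}(2), this is a function on $\Omega$ and $c(qq')=c(q)+\pi(q)c(q')$. Since $\|c(q)\|\leq d_2(f,qf)$, the cocycle $c:Q\to L^2(\Omega)$ is continuous. So $\chi(q)=\int c(q)$ is a continuous homomorphism. Lemma \ref{rays}(1) gives $c(a^j)/j\to\lambda$ almost everywhere. By Birkhoff's theorem, $\chi(a)=\lambda\neq0$.

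Let $c_0=c-\chi$, a cocycle with values in $L_0^2$. Each $l\in\Lambda$ commutes with $a$, so
\[
(\pi(l)-1)c_0(a^j)=(\pi(a^j)-1)c_0(l).
\]
By Lemma \ref{gap}(1), $c_0(a^j)$ is bounded in $j\in\Z$. Thus the isometry $v\mapsto\pi(a)v+c_0(a)$ of $L_0^2$ has a fixed point $u$. The cocycle $c_1(q)=c_0(q)+\pi(q)u-u$ vanishes at $a$, and therefore
\[
c_1(a^{-j}qa^j)=\pi(a^{-j})c_1(q).
\]
For $q\in L$ this says that $c_1(q)$ is $a$-invariant, so $c_1(q)=0$ by (L3). For $q\in\exp\mathfrak u$ we have $a^{-j}qa^j\to1$, so $c_1(q)=0$ by continuity. Hence $c_1=0$.

Put $B(g,x)=b_g(x)-b_g(f(g))+u(g)$. It is invariant under $\Gamma$, and for each $q$,
\[
B(gq,x)-B(g,x)=c(q)(g)+u(gq)-u(g)=\chi(q)
\]
for almost every $g$. By Fubini's theorem we may change $B(\cdot,x_0)$ on a null set so that this holds for all $q$ and all $g$ in a conull $Q$-invariant set (cf.\ \cite[Appendix B]{zimmer}). The set on which $\Gamma$-invariance then fails is null and $Q$-invariant. We remove it, together with the $\Gamma$-translates of all discarded sets.
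\end{proof}

The following estimate is the heart of the proof. A sum of two opposite Busemann functions decreases only sublinearly, while $\Lambda$ carries any set of measure $e^{-t}$ into a typical set within distance $O(t)$. Together these give a tail which is smaller than every exponential.

\begin{proposition}\label{tail}
For every $\tau>0$ and $x\in X$ we have $\int_Ke^{-\tau B^+(k,x)}\,dk<\infty$.
\end{proposition}

The integral makes sense because $G^+$ is conull and $Q^+$-invariant, so that it meets $K$ in a conull set.

\begin{proof}
For $g\in G^+\cap G^-$ put $\Psi(g,x)=B^+(g,x)+B^-(g,x)$. Then
\[
\Psi(\gamma gl,\gamma x)=\Psi(g,x)\qquad(\gamma\in\Gamma,\ l\in\Lambda).
\]
In particular $\psi(g)=\Psi(g,f(g))$ is a function on $\Omega$. Fix $\varepsilon>0$. By Lemmas \ref{opposite} and \ref{rays}(3),
\[
\psi_\varepsilon(g)=\inf_{x\in X}\big(\Psi(g,x)+\varepsilon\,d(x,f(g))\big)
\]
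is finite almost everywhere. It is a measurable function on $\Omega$, since $X$ is separable. Choose $M$ so that $E'=\{r\leq M,\ \psi_\varepsilon\geq-M\}$ has measure at least $1/2$.

Suppose that $E_t=\{\psi\leq-t\}$ has positive measure. Lemma \ref{gap}(2) gives $g\in E_t$ and $l\in\Lambda$ with $gl\in E'$ and $|l|\leq C_0(1-\log\mu(E_t))$. Using Lemma \ref{mapf}(2), we obtain
\begin{align*}
-t\geq\Psi(g,f(g))=\Psi(gl,f(g))&\geq-M-\varepsilon\,d(f(gl),f(g))\\
&\geq-M-\varepsilon C_1(1+M+|l|).
\end{align*}
Therefore $\mu(E_t)\leq C_\varepsilon\exp(-t/(\varepsilon C_0C_1))$. The constants $C_0$ and $C_1$ do not depend on $\varepsilon$. As $\varepsilon$ is arbitrary, $e^{-\tau\psi}$ is integrable on $\Omega$ for every $\tau>0$. Since $|\Psi(g,x)-\psi(g)|\leq2d(x,f(g))$, the function $e^{-\tau\Psi(\cdot,x)}$ is locally integrable on $G$.

It remains to separate the two factors. Define $\phi^\pm(kQ^\pm)=e^{-\tau B^\pm(k,x)}$ for $k\in K$. These are well defined and positive almost everywhere on $G/Q^\pm$, because $G=KQ^\pm$ and $\chi^\pm$ vanishes on $K\cap Q^\pm$. On compact subsets of $G$, the product $\phi^+(gQ^+)\phi^-(gQ^-)$ is at most a constant times $e^{-\tau\Psi(g,x)}$. The map $g\mapsto(gQ^+,gQ^-)$ is a submersion, since the Lie algebras of $Q^+$ and $Q^-$ span that of $G$. Hence $\phi^+\otimes\phi^-$ is integrable on a product neighborhood of each point $(gQ^+,gQ^-)$. As $\phi^->0$, Fubini's theorem shows that $\phi^+$ is integrable near each point of the compact space $G/Q^+$.
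\end{proof}

\begin{proposition}\label{mapp}
There is a $\Gamma$-equivariant Lipschitz map $p:X\to S_i$.
\end{proposition}

\begin{proof}
For $q\in Q^+$ let $\Delta(q)=|\det(\operatorname{Ad}q|_{\mathfrak u^+})|$. We recall the standard integration formula on $G/Q^+$. If a measurable function $\phi$ on $G$ satisfies $\phi(gq)=\Delta(q)^{-1}\phi(g)$ and is integrable over $K$, then
\begin{equation}\label{density}
\int_K\phi(hk)\,dk=\int_K\phi(k)\,dk\qquad(h\in G).
\end{equation}
Since $Q^+$ is a maximal parabolic subgroup, the continuous homomorphisms $Q^+\to\R$ form a one-dimensional space. Both $\log\Delta$ and $\chi^+$ are positive at $a$. So $\log\Delta=\kappa\chi^+$ for some $\kappa>0$.

Let $v_0$ span the top exterior power of $\mathfrak u^+$ inside the exterior algebra of the Lie algebra of $G_i$. Then $qv_0=\pm\Delta(q)v_0$ for $q\in Q^+$. Let $V$ be the span of $Gv_0$, which is also the span of $Kv_0$. For $x\in X$ put
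\[
\phi_x(g)=e^{-3\kappa B^+(g,x)}\,gv_0\otimes gv_0,\qquad P(x)=\int_K\phi_x(k)\,dk .
\]
The integral converges by Proposition \ref{tail}. It is a positive definite symmetric tensor, because $Kv_0$ spans $V$. We have $\phi_x(gq)=\Delta(q)^{-1}\phi_x(g)$ and $\phi_{\gamma x}(\gamma g)=\gamma\phi_x(g)$. Hence (\ref{density}) gives $P(\gamma x)=\gamma P(x)$. Busemann functions are $1$-Lipschitz, so
\[
e^{-3\kappa d(x,x')}P(x)\leq P(x')\leq e^{3\kappa d(x,x')}P(x).
\]
Thus $P$ is a Lipschitz map to the symmetric space $\mathrm{GL}(V)/\mathrm O(V)$ of positive definite tensors.

The group $G$ acts on $V$ through a non-trivial representation of $G_i$. The orbit of the tensor defined by the Cartan involution is a totally geodesic copy of $S_i$, up to scale. Let $p$ be the composition of $P$ with the nearest point projection onto this orbit.
\end{proof}

\section{Actions of lattices on $\CAT$ spaces}\label{sec:lattice}

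Let $m=\dim S_i$ and $F=p\circ f:S\to S_i$. This map is equivariant and locally Lipschitz, so it is differentiable almost everywhere.

\begin{lemma}\label{degree}
There is a point at which $F$ is differentiable and $dF$ has rank $m$.
\end{lemma}

\begin{proof}
Let $\pr:S\to S_i$ be the projection. By Lemma \ref{mapf} and equivariance,
\[
\|dF_s\|\leq C(1+r(s)),\qquad d(F(s),\pr(s))\leq C(1+r(s)).
\]
Let $h:S\times[0,1]\to S_i$ be the geodesic homotopy from $\pr$ to $F$. It is equivariant and locally Lipschitz. Convexity of the metric of $S_i$ gives $\|dh\|\leq C(1+r)$.

Let $\alpha$ be the volume form of $S_i$. Let $\alpha'$ be the pullback to $S$ of the volume form of the product of the other factors, with $\alpha'=1$ if $G$ is simple. Put $\eta=\int_0^1\iota_{\partial_t}h^*\alpha\,dt$. The homotopy formula, which extends to locally Lipschitz maps by smoothing, gives
\[
d(\eta\wedge\alpha')=F^*\alpha\wedge\alpha'-\pr^*\alpha\wedge\alpha'
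\]
in the sense of distributions. The three forms $\eta\wedge\alpha'$, $F^*\alpha\wedge\alpha'$ and $\pr^*\alpha\wedge\alpha'$ are $\Gamma$-invariant and bounded by $C(1+r)^m$.

By Selberg's lemma, the image of $\Gamma$ in $\mathrm{Isom}(S)$ has a torsion-free subgroup $\Gamma'$ of finite index. The three forms descend to the complete oriented manifold $\mathcal M=\Gamma'\backslash S$, and they are integrable by Lemma \ref{gap}(3). Choose smooth compactly supported functions $0\leq\theta_j\leq1$ with $\theta_j\to1$ pointwise and $\sup\|d\theta_j\|\to0$. Then $\int d\theta_j\wedge\eta\wedge\alpha'\to0$, and so
\[
\int_{\mathcal M}F^*\alpha\wedge\alpha'=\int_{\mathcal M}\pr^*\alpha\wedge\alpha'=\pm\operatorname{vol}(\mathcal M)\neq0 .
\]
Hence $F^*\alpha\neq0$ on a set of positive measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
We already know that $\nu\leq\min_j\dim S_j$. Let $s$ be a point given by Lemma \ref{degree}, and let $W\subseteq T_sS$ be an $m$-dimensional subspace on which $dF_s$ is injective. Let $X_\omega$ be the ultralimit of the spaces $(X,jd)$, $j\to\infty$, based at $f(s)$. As $f$ is locally Lipschitz, the formula $e(w)=(f(\exp_s(w/j)))_j$ defines a Lipschitz map $e:W\to X_\omega$. Moreover,
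\[
\operatorname{Lip}(p)\,d(e(w),e(w'))\geq\lim_{j\to\infty}j\,d\big(F(\exp_s\tfrac wj),F(\exp_s\tfrac{w'}j)\big)=\|dF_s(w-w')\| .
\]
So $e$ is injective, and $X_\omega$ contains an $m$-dimensional ball. Lemma \ref{dim}(1) gives $\nu\geq m=\dim S_i$.
\end{proof}

\section{Actions of matrix groups on $\CAT$ spaces}

\begin{lemma}\label{hellyring}
Let $R$ be a finitely generated associative ring and $n\geq3$. Then $\fd(E_n(R))\geq n-1$.
\end{lemma}

\begin{proof}
Let $E_n(R)$ act on a complete $\CAT$ space $X$ with $\dim X<n-1$. By Theorem \ref{lattice}, $\SL_n(\Z)$ has a fixed point, so Lemma \ref{root} applies. The rest is the Helly argument of \cite{farb,ye0,ye}.

Let $V$ be the additive group spanned by $1$ and a finite set of ring generators. By (\ref{comm}), the $n$ subgroups
\[
e_{12}(V),\ e_{23}(V),\ \dots,\ e_{n-1,n}(V),\ e_{n1}(V)
\]
generate $E_n(R)$. Let $V^k$ be the additive span of the products of $k$ elements of $V$. The first $n-1$ subgroups lie in the group of upper unitriangular matrices whose $(i,j)$ entry belongs to $V^{j-i}$. This group is the product, in a suitable order, of the groups $e_{ij}(V^{j-i})$. So it is bounded by Lemma \ref{root}. After a cyclic permutation of the indices, the same holds for any $n-1$ of the subgroups. Apply Lemma \ref{dim}(3) to their fixed point sets.
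\end{proof}

\begin{proof}[Proof of Theorem \ref{rings}]
(1) The lower bound is Lemma \ref{hellyring}. Since $R$ is finitely generated as a ring but not as a group, some $x\in R$ is not integral over $\Z$. The ring has finitely many minimal primes, and their intersection is nilpotent. So $x$ is still not integral modulo one of them, say $\mathfrak p$. Let $k$ be the field of fractions of $R/\mathfrak p$ and $k_0$ its prime field. In $k$, the element $x$ is either transcendental over $k_0$ or a non-integral algebraic number. In both cases $k_0(x)$ has a discrete valuation which is negative at $x$. It extends to a discrete valuation of the finitely generated extension $k$.

Then $E_n(R)$ acts on the affine building of $\SL_n$ over the completion of $k$. This is a complete $\CAT$ space of dimension $n-1$, and the matrices fixing a given point have entries of bounded absolute value (see \cite{abr}). So the matrices $e_{12}(x^j)$, $j\geq1$, have no common fixed point.

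(2) Write
\[
R\otimes\Q=(F_1\times\dots\times F_s)\oplus\mathfrak n,
\]
where $\mathfrak n$ is the nilradical and the first summand is a subalgebra which is a product of number fields. Here $s\geq1$, because $R$ is infinite. Ring homomorphisms from $R$ to $\R$ or $\mathbb C$ correspond to embeddings of the fields $F_j$. Let $D=n(n+1)/2-1$ if some $F_j$ has a real embedding, and $D=n^2-1$ otherwise. The action on $\SL_n(\R)/\mathrm{SO}(n)$, respectively on $\SL_n(\mathbb C)/\mathrm{SU}(n)$, shows that $\fd(E_n(R))\leq D$.

Conversely, let $E_n(R)$ act on $X$ with $\dim X<D$. Choose an integer $t\geq1$ which kills the torsion of $R$. The ideal $tR$ is torsion-free, and we identify it with a full lattice in $R\otimes\Q$. Let $\mathcal O_j$ be the ring of integers of $F_j$, and choose an integer $b\geq1$ with $I_j:=b\mathcal O_j\subseteq tR$ for all $j$. The set $J=tR\cap\mathfrak n$ is a nilpotent ideal of $R$. The subgroup $I_1\oplus\dots\oplus I_s\oplus J$ has finite index in $R$, so it contains $cR$ for some integer $c\geq1$.

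Let $\Gamma_j$ be the congruence subgroup of level $I_j$ in $\SL_n(\mathcal O_j)$. Its elements have the form $1+A$, where $A$ has entries in $I_j$. Reading the same expression over $R$ embeds $\Gamma_j$ in $\SL_n(R)$. The images commute with each other, since $I_jI_{j'}=0$ for $j\neq j'$. The elementary matrices with entries in $I_j$ generate a subgroup of finite index in $\SL_n(\mathcal O_j)$ \cite{bms,tits}. Hence $\Gamma_j'=\Gamma_j\cap E_n(R)$ has finite index in $\Gamma_j$. It is an irreducible lattice in a product of copies of $\SL_n(\R)$ and $\SL_n(\mathbb C)$, one for each infinite place of $F_j$. By Theorem \ref{lattice}, each $\Gamma_j'$ is bounded.

The bounded group $\Gamma_1'\cdots\Gamma_s'$ contains $e_{12}(1)^{tb}$. So $e_{12}(1)$ has a fixed point, and every $e_{ij}(R)$ is bounded by Lemma \ref{root}. Let $\SL_n(R,J)$ be the kernel of reduction modulo $J$. Elements of $1+J$ are units, so Gaussian elimination reduces each matrix in this kernel to a diagonal matrix of determinant one. By Whitehead's lemma, such a diagonal matrix is a product of elementary matrices. The total number of elementary matrices used is bounded in terms of $n$. Hence $\SL_n(R,J)$ is a bounded subgroup of $E_n(R)$.

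Finally, suppose that $g\in\SL_n(R)$ is congruent to $1$ modulo $cR$. Then $g=1+A_1+\dots+A_s+B$, where $A_j$ has entries in $I_j$ and $B$ has entries in $J$. Projecting to $F_j$ shows that $1+A_j\in\Gamma_j$. Thus $g\in\Gamma_1\cdots\Gamma_s\,\SL_n(R,J)$. It follows that the bounded group $\Gamma_1'\cdots\Gamma_s'\,\SL_n(R,J)$ has finite index in $\SL_n(R)$, and so in $E_n(R)$. Therefore $E_n(R)$ has a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $\SL_n(\Z)$ acts through its image in $E_n(R)$, and it has a fixed point by Theorem \ref{lattice}. By Lemma \ref{root}, so does each elementary matrix. Case (1) is Lemma \ref{hellyring}. In case (2), either $R$ is finite, and then so is $E_n(R)$, or Theorem \ref{rings}(2) applies.
\end{proof}

\begin{remark}
Some finiteness assumption on $R$, such as the one made in \cite[Section 5]{ye}, is needed for a global fixed point. The countable group $E_n(\Q)$ is not finitely generated, so it acts on a tree without a fixed point \cite[I.6.1]{serre}.
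\end{remark}

\begin{thebibliography}{99}

\bibitem{abr} P. Abramenko and K. Brown, \emph{Buildings: Theory and Applications}, Springer, 2008.

\bibitem{ab} S. Adams and W. Ballmann, Amenable isometry groups of Hadamard spaces, \emph{Math. Ann.} 312 (1998).

\bibitem{bbbs} S. Bader, Sh. Bader, U. Bader and R. Sauer, Fixed point properties and cohomology of Banach representations of arithmetic groups, arXiv:2609.24951.

\bibitem{bms} H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$, \emph{Publ. Math. IH\'ES} 33 (1967).

\bibitem{bcg} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, \emph{Geom. Funct. Anal.} 5 (1995).

\bibitem{bridson} M. Bridson, Helly-type theorems, $\CAT$ spaces, and actions of automorphism groups of free groups, arXiv:2505.00943.

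\bibitem{bh} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{cm} P.-E. Caprace and N. Monod, Isometry groups of non-positively curved spaces: structure theory, \emph{J. Topol.} 2 (2009).

\bibitem{cowling} M. Cowling, Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples, in \emph{Lecture Notes in Math.} 739, Springer, 1979.

\bibitem{farb} B. Farb, Group actions and Helly's theorem, \emph{Adv. Math.} 222 (2009).

\bibitem{fl} M. Fr\k{a}czyk and B. Lowe, Minimal submanifolds and waists of locally symmetric spaces, preprint, 2024.

\bibitem{gkm} T. Gelander, A. Karlsson and G. Margulis, Superrigidity, generalized harmonic maps and uniformly convex spaces, \emph{Geom. Funct. Anal.} 17 (2008).

\bibitem{gm} M. Gromov and V. Milman, A topological application of the isoperimetric inequality, \emph{Amer. J. Math.} 105 (1983).

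\bibitem{hijkw} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, Torsion subgroups and fixed-point rigidity in $\CAT$ geometry, arXiv:2603.26158.

\bibitem{hurewicz} W. Hurewicz, Sur la dimension des produits cart\'esiens, \emph{Ann. of Math.} 36 (1935).

\bibitem{ivanov} S. Ivanov, On Helly's theorem in geodesic spaces, arXiv:1401.6654.

\bibitem{izeki} H. Izeki, Isometric group actions with vanishing rate of escape on $\CAT$ spaces, \emph{Geom. Funct. Anal.} 33 (2023).

\bibitem{ik} H. Izeki and A. Karlsson, Torsion groups of subexponential growth cannot act on finite-dimensional $\CAT$-spaces without a fixed point, arXiv:2404.19273.

\bibitem{km} A. Karlsson and G. Margulis, A multiplicative ergodic theorem and nonpositively curved spaces, \emph{Comm. Math. Phys.} 208 (1999).

\bibitem{kleiner} B. Kleiner, The local structure of length spaces with curvature bounded above, \emph{Math. Z.} 231 (1999).

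\bibitem{lmr} A. Lubotzky, S. Mozes and M. S. Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, \emph{Publ. Math. IH\'ES} 91 (2000).

\bibitem{monod} N. Monod, Superrigidity for irreducible lattices and geometric splitting, \emph{J. Amer. Math. Soc.} 19 (2006).

\bibitem{serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{sturm} K.-T. Sturm, Probability measures on metric spaces of nonpositive curvature, \emph{Contemp. Math.} 338 (2003).

\bibitem{tits} J. Tits, Syst\`emes g\'en\'erateurs de groupes de congruence, \emph{C. R. Acad. Sci. Paris} 283 (1976).

\bibitem{ye0} S. Ye, Low-dimensional representations of matrix groups and group actions on $\CAT$ spaces and manifolds, arXiv:1207.6747.

\bibitem{ye} S. Ye, Rigidity of matrix group actions on $\CAT$ spaces with possible parabolic isometries and uniquely arcwise connected spaces, arXiv:2002.05320.

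\bibitem{zimmer} R. Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
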